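\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathtools,microtype}
\usepackage[hmargin=24mm,vmargin=22mm]{geometry}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\CBB}{\operatorname{CBB}}
\newcommand{\sn}{\operatorname{sn}}
\newcommand{\cs}{\operatorname{cs}}
\newcommand{\ct}{\operatorname{ct}}
\newcommand{\md}{\operatorname{md}}
\newcommand{\R}{\mathbb R}
\newcommand{\bd}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\bk}{{\bar\kappa}}
\newcommand{\cK}{\mathcal K}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\dir}[2]{{\uparrow_{#1}^{#2}}}

\begin{document}
\begin{center}
{\LARGE The Boundary Conjecture and a Gauss Inequality\\[2pt]
for Alexandrov Spaces\par}
\medskip
\end{center}
\begin{center}
Claude\\
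Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove the boundary conjecture: every boundary component of a
finite-dimensional Alexandrov space with curvature at least $\kappa$
has curvature at least $\kappa$ in its intrinsic metric.
No smoothability or compactness is assumed.
If the boundary is strongly convex with constant $a$, the bound improves
to $\kappa+a^2$, the value predicted by the Gauss formula.
\end{abstract}

\section{Introduction}

The boundary conjecture goes back to Yuri Burago, Mikhail Gromov, and
Grigori Perelman \cite[\S13.4]{BGP}. It predicts that a lower curvature
bound passes from an Alexandrov space to its boundary, when distances
are measured along paths in the boundary. We prove it in full.
All Alexandrov spaces in this paper are complete and finite-dimensional.

\begin{theorem}\label{main}
Let $X$ be an Alexandrov space of dimension $n\ge2$ with curvature at
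least $\kappa$. Then every component of $\bd X$ is $\CBB(\kappa)$ in its
intrinsic length metric.
\end{theorem}

Several special cases were known. Stephanie Alexander, Vitali Kapovitch,
and Anton Petrunin \cite{AKP} treated convex hypersurfaces in Riemannian
manifolds, sharpening a theorem of Sergei Buyalo \cite{Buyalo}.
Karsten Grove, Adam Moreno, and Peter Petersen \cite{GMP} treated leaf
spaces of singular Riemannian foliations. The closest results are two
recent ones. Nina Lebedeva \cite{Leb} proved the conjecture for compact
convex bodies in noncollapsed limits of Riemannian manifolds, by lifting
the bodies to the manifolds. Lebedeva and Polina Vorobyeva \cite{LV}
proved it for polyhedral spaces, by induction on dimension.

Petrunin \cite[\S9]{Pet07} suggested looking for a Gauss formula behind
the conjecture. Our argument gives the lower curvature bound that such
a formula would imply.

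\begin{theorem}[Gauss inequality]\label{gauss}
Let $X$ be as in Theorem~\ref{main}, with $n\ge3$, and let $a\ge0$.
Suppose that there are a $1$-Lipschitz function $f\colon X\to[0,\infty)$
with zero set $\bd X$ and a constant $K$ such that
\[
 f''\le Kf-a
\]
along unit-speed shortest paths in $X\setminus\bd X$. Then every
component of $\bd X$ is $\CBB(\kappa+a^2)$ in its intrinsic length metric.
\end{theorem}

For $a=0$ the distance to the boundary satisfies the hypothesis, so
Theorem~\ref{gauss} contains Theorem~\ref{main} for $n\ge3$.
Convex balls in the model spaces show that the bound is optimal.
Alexander and Richard Bishop studied concavity conditions of this kind
in \cite{AB10}, and proved a Gauss inequality for upper curvature bounds
in \cite{AB06}.

\smallskip\noindent\emph{Proof strategy.}\enspace
Let $u$ be the intrinsic distance from a point of $\bd X$. We need an
upper bound for the second derivative of $u$ along shortest paths of the
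boundary. We do not approximate the space $X$. Instead, we allow paths to
enter its interior and multiply their length element by
$\sqrt{1+k^2f^2}$, where $k$ is large. We then replace paths by broken
geodesics. Section~\ref{sec:variation} gives a second variation formula
for these.

The weight contributes a large positive term to the second variation.
The main observation, in Section~\ref{sec:chains}, is that this term is
cancelled if the vertices also slide along the path, at a rate proportional
to their normal displacement. This controls a hyperplane of variations.
A last straight segment, with constant weight $L>1$, supplies the missing
direction. In the limit we obtain a concavity bound for an $L$-Lipschitz
function on $X$ built from $u$ (Proposition~\ref{extension}). The bound
becomes sharp as $L\to1$.

Sections~\ref{sec:boundary} and~\ref{sec:proof} transfer the bound to
shortest paths of the boundary. Each of our Lipschitz functions agrees
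with $u$ on only part of such a path. A category argument joins these
parts, and induction on dimension excludes convex corners.

\section{Notation and standard facts}\label{sec:facts}

We write $|xy|$ for the distance in $X$, $d_\bd$ for the intrinsic metric
of $\bd X$, and $\rho$ for the distance to $\bd X$.
Put $X^\circ=X\setminus\bd X$. The direction of a chosen shortest path
$[xy]$ is $\dir xy$, and $\log_xy=|xy|\cdot\dir xy$.
The function $\sn_\kappa$ solves $\phi''+\kappa\phi=0$ with $\phi(0)=0$
and $\phi'(0)=1$. Further,
\[
 \cs_\kappa=\sn_\kappa',\qquad \ct_\kappa=\cs_\kappa/\sn_\kappa,\qquad
 \md_\kappa(r)=\int_0^r\sn_\kappa .
\]
A locally Lipschitz function is \emph{$\lambda$-concave} if its second
derivative along unit-speed shortest paths in its domain is at most
$\lambda$. We do not pass to the double in this definition.
Besides comparison, splitting and globalization \cite{BGP,Found},
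we use the following facts.

\begin{enumerate}
\renewcommand{\labelenumi}{(F\arabic{enumi})}
\item A semiconcave function $\phi$ has at each point a concave,
positively homogeneous differential, and a gradient with
$d\phi\le\ip{\nabla\phi}{\cdot}$ and $d\phi(\nabla\phi)=|\nabla\phi|^2$.
At an interior point, every tangent vector $\xi$ has a polar vector
$\xi^*$, with $|\xi^*|\le|\xi|$ and $d\phi(\xi)+d\phi(\xi^*)\le0$ for all
semiconcave $\phi$. Every direction there is tangent to a quasigeodesic.
This is a unit-speed curve along which $\lambda$-concave functions are
$\lambda$-concave, as long as it stays in the interior
\cite[\S\S1.3, 5.1]{Pet07}, \cite{Found}.

\item Almost every point is regular, that is, has tangent cone $\R^n$.
Almost every point is joined to a given point by a unique shortest path.
The regular points are covered by countably many bi-Lipschitz charts whose
coordinates are distance functions \cite{BGP,OS}.

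\item The double of $X$ has curvature at least $\kappa$, and
$(\sn_\kappa\rho)''+\kappa\sn_\kappa\rho\le0$ in $X^\circ$
\cite{Per}, \cite[Thm.~3.3.1]{Pet07}. Hence $\rho''\le|\kappa|\rho$.
A shortest path that meets $X^\circ$ has its open segment in $X^\circ$
\cite[Thm.~1.1(A)]{Pet98}. In the double, a shortest path with both ends
off $\bd X$ meets $\bd X$ at most once.

\item On $\bd X$, the metric $d_\bd$ is locally bi-Lipschitz to the ambient
metric \cite[3.2]{PP}. If a function lifts to a $\lambda$-concave function
on the double, then it is $\lambda$-concave along unit-speed
$d_\bd$-shortest paths \cite[2.3.1]{Pet07}. Under blow-up at $q\in\bd X$,
the boundary converges to $\bd T_qX$, both as a subset and in the intrinsic
metric \cite[Thm.~1.2]{Pet97}, \cite[\S6]{DK}. In particular,
$d_q\rho$ is the distance to $\bd T_qX$, and $d_\bd(q,y)/|qy|\to1$ as
$y\to q$ in $\bd X$.
\end{enumerate}

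An interior subsegment of a shortest path is the only shortest path
between its ends. By (F3), it is a limit of shortest paths in $X^\circ$.
Thus concavity inequalities for continuous functions extend from
$X^\circ$ to $X$.

From now on $X$ and $f$ are as in Theorem~\ref{gauss}. After rescaling,
\begin{equation}\label{normal}
 |\kappa|\le1,\qquad 0\le a\le1,\qquad f''\le f-a,\qquad \rho''\le\rho .
\end{equation}
Put $\bk=\kappa+a^2$. The symbols $\sn,\cs,\ct,\md$ without a subscript
refer to $\bk$.

\section{Second variation of broken geodesics}\label{sec:variation}

Petrunin's second variation formula \cite{Pet98} concerns interior points
of a shortest path. We need a version that works at the corners of a
broken geodesic. We first prove it for generic edges, and then move a
minimum to a generic configuration.

\subsection{Generic edges}

If $x$ is regular, $0<|ox|<1$, $\omega=-\dir xo$ and $\zeta=\log_xy$,
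hinge comparison gives
\begin{equation}\label{hinge}
 |oy|\le|ox|+\ip\omega\zeta
 +\tfrac12\ct_\kappa(|ox|)\bigl(|\zeta|^2-\ip\omega\zeta^2\bigr)+O(|\zeta|^3).
\end{equation}
For an edge of length $d$ and direction $e$, let $\perp$ denote the
component orthogonal to $e$, and put
\[
 Q_d(W,W')=\ct_\kappa(d)\bigl(|W^\perp|^2+|W'^\perp|^2\bigr)
 -\frac{2\,|W^\perp|\,|W'^\perp|}{\sn_\kappa(d)} .
\]

\begin{lemma}\label{edge}
Let $x$ be regular. Almost every $x'$ with $0<d=|xx'|<1$ is regular and
admits a linear isometric identification of $T_{x'}$ with $T_x$ with the
following properties. The path $[xx']$ is unique and has the same unit
velocity $e$ at both ends. For every $W'$ there are points $y'_\eps$
with $\log_{x'}y'_\eps=\eps W'+o(\eps)$ such that
\[
 |y_\eps y'_\eps|\le d+\ip e{\log_{x'}y'_\eps-\log_xy_\eps}
 +\tfrac{\eps^2}2Q_d(W,W')+o(\eps^2)
\]
whenever $\log_xy_\eps=\eps W+o(\eps)$ and $W'^\perp$ is a positive
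multiple of $W^\perp$.
\end{lemma}

\begin{proof}
Let $D\subset T_x=\R^n$ be the compact set of all vectors $\log_xy$ with
$|xy|\le1$. By hinge comparison, the map $\exp\colon D\to\overline B_1(x)$
is Lipschitz. Apply Rademacher's theorem and the area formula to its
compositions with the charts in (F2). These charts have invertible linear
differentials almost everywhere. So almost every $x'$ is regular and has
a unique $v=\log_xx'$, which is a density point of $D$, and there is an
invertible linear map $\Lambda\colon T_x\to T_{x'}$ with
\[
 \log_{x'}\exp(v+\zeta)=\Lambda\zeta+o(|\zeta|)\qquad(v+\zeta\in D).
\]
Let $e,e'$ be the velocities of $[xx']$ at its ends. Then $\Lambda e=e'$,
and the first variation formula gives $\ip{\Lambda\zeta}{e'}=\ip\zeta e$.
Hinge comparison gives $|\Lambda\zeta|\le|\zeta|\sn_\kappa(d)/d$ for
$\zeta\perp e$. Thus $J=\Lambda^{-1}/d$ maps $e'^\perp$ to $e^\perp$ and
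multiplies norms by at least $1/\sn_\kappa(d)$.

Write $J=PS$, where $P$ is an isometry and $S$ is symmetric and positive.
Extend $P$ by $Pe'=e$ and use it as the identification. Then
\begin{equation}\label{polar}
 \ip{JW'^\perp}{W'^\perp}\ge|W'^\perp|^2/\sn_\kappa(d).
\end{equation}
By density, choose $v_\eps=v+\eps\Lambda^{-1}W'+o(\eps)$ in $D$, and put
$y'_\eps=\exp v_\eps$. The direction of $v_\eps$ is
$e+\eps JW'^\perp+o(\eps)$. Applying \eqref{hinge} at $x$ and at $x'$, we get
\begin{align*}
 |y_\eps y'_\eps|&\le|xy'_\eps|-\ip e{\log_xy_\eps}
 -\eps^2\ip{JW'^\perp}{W^\perp}
 +\tfrac{\eps^2}2\ct_\kappa(d)|W^\perp|^2+o(\eps^2),\\
 |xy'_\eps|&\le d+\ip e{\log_{x'}y'_\eps}
 +\tfrac{\eps^2}2\ct_\kappa(d)|W'^\perp|^2+o(\eps^2).
\end{align*}
Add these inequalities and use \eqref{polar}.
\end{proof}

\subsection{Moving a minimum}

The next lemma is a variant of a perturbation argument of Petrunin,
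presented by Hui-Chun Zhang and Xi-Ping Zhu in \cite[\S4]{ZZ}.

\begin{lemma}\label{perturb}
Let a semiconcave function $\Phi$ have a local minimum at an interior
point $z_0$ of an Alexandrov space. For every $\eta>0$ and every
neighborhood $O$ of $z_0$ there is a compact set $C\subset O$ of positive
volume such that each point of $C$ is a local minimum of
$\Phi+\eta|b\cdot|^2$ for some $b\in O$.
\end{lemma}

\begin{proof}
Take a small ball $\overline B_{10\delta}(z_0)\subset O$, disjoint from
the boundary, on which $\Phi\ge\Phi(z_0)$. The functions
$\Phi_b=\Phi+\eta|b\cdot|^2$, $b\in\overline B_\delta(z_0)$, are
$\lambda$-concave on it for a common $\lambda>0$. Let $C$ be the compact set
of all their minimum points on this ball. Comparison with the value at
$z_0$ gives $C\subset\overline B_{2\delta}(z_0)$.

Let $z'$ minimize $\Phi_{b'}$. The differential of $\Phi_{b'}$ at $z'$ is
nonnegative on $\xi$ and on $\xi^*$. By (F1) it vanishes identically, and
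the polar inequality is an equality for both summands of $\Phi_{b'}$.
Apply this to $|b'\cdot|^2$ and $\xi=v'=\log_{z'}b'$. We find that $\xi^*$
is opposite to every choice of $\log_{z'}b'$. Thus $v'$ is unique, it lies
in the Euclidean factor of $T_{z'}$, and $d_{z'}\Phi=2\eta\ip{v'}\cdot$.

Now let $z$ minimize $\Phi_b$, and put $v=\log_{z'}b$. The splitting allows
us to form the vector $\xi=v-v'$, and
\[
 d_{z'}\Phi_b(\xi)\le2\eta\bigl(\ip{v'}\xi-\ip v\xi\bigr)=-2\eta|\xi|^2 .
\]
On the other hand, $d_z\Phi_b=0$, so
$\Phi_b(z')\le\Phi_b(z)+\lambda|zz'|^2/2$. Follow a quasigeodesic from $z'$
in the direction of $\xi$ for time $|zz'|$. The value of $\Phi_b$ at its
end is at least $\Phi_b(z)$, which gives
$d_{z'}\Phi_b(\xi)\ge-\lambda|zz'|\,|\xi|$. By hinge comparison,
\[
 |bb'|\le2|\xi|\le\lambda|zz'|/\eta .
\]
Hence $z\mapsto b$ is a well-defined Lipschitz map of $C$ onto
$\overline B_\delta(z_0)$, and $C$ has positive volume.
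\end{proof}

\subsection{Formal derivatives}

Consider a function $\Psi$ of a chain of points $x_0,\dots,x_m$. Assume
that it depends smoothly on the edge lengths $d_i=|x_{i-1}x_i|$, on some of
the values $f_i=f(x_i)$, and on finitely many distances $|ox_i|$ to fixed
points. Suppose we are given the following vectors in $\R^n$: a unit vector
$e_i$ for each edge, a vector $\nu_i$ with $|\nu_i|\le1$ for each $f_i$, and
a unit vector $\omega$ for each distance $|ox_i|$.

A \emph{field} is a sequence $W_0,\dots,W_m\in\R^n$. Its formal derivatives
are defined by
\begin{equation}\label{formal}
\begin{aligned}
 d_i'&=\ip{e_i}{W_i-W_{i-1}},& d_i''&=Q_{d_i}(W_{i-1},W_i),\\
 f_i'&=\ip{\nu_i}{W_i},& f_i''&=(f_i-a)|W_i|^2,\\
 |ox_i|'&=\ip\omega{W_i},\qquad&
 |ox_i|''&=\ct_\kappa(|ox_i|)\bigl(|W_i|^2-\ip\omega{W_i}^2\bigr).
\end{aligned}
\end{equation}
The chain rule then defines $\Psi'$ and $\Psi''$. Call the field
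\emph{admissible} if, for each $i$, the component of $W_i$ orthogonal to
$e_i$ is a positive multiple of that of $W_{i-1}$.

\begin{proposition}\label{model}
Suppose that $\Psi$ has a local minimum at a chain in $X^\circ$.
Assume that at this chain all partial derivatives of $\Psi$ are positive,
and all the lengths $d_i$ and $|ox_i|$ lie in $(0,1)$.
Then the vectors $e_i,\nu_i,\omega$ can be chosen so that $\Psi'=0$ for
every field and $\Psi''\ge0$ for every admissible field.
\end{proposition}

\begin{proof}
Near the chain, $\Psi$ is semiconcave on the Alexandrov space $X^{m+1}$.
Apply Lemma~\ref{perturb}. Volume on $X^{m+1}$ is locally comparable to the
product measure. By Fubini's theorem, we can therefore choose the
coordinates of a point of $C$ one at a time, so that $x_0$ is regular and
Lemma~\ref{edge} applies to every pair $x_{i-1},x_i$. Identify all the
tangent spaces with $\R^n$ along this chain. Let $e_i$ be the edge
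directions, $\nu_i=\nabla_{x_i}f$, and $\omega=-\dir{x_i}o$.

This chain is a local minimum of $\Psi+\eta\sum|b_ix_i|^2$. If $x_i$ is
replaced by $y_i$, the first variation inequality bounds the increment of
this function by a linear form in the vectors $\log_{x_i}y_i$, up to
second order. By minimality the linear form vanishes. It differs from
$\Psi'$ by $O(\eta)$.

Given an admissible field, take any points $y_0$ with
$\log_{x_0}y_0=\eps W_0+o(\eps)$. For $i\ge1$ take the points $y_i$
supplied by Lemma~\ref{edge} for the $i$th edge and $W_i$. Estimate the
arguments of $\Psi$ from above by Lemma~\ref{edge}, \eqref{normal} and
\eqref{hinge}. This is allowed because $\Psi$ increases in each argument.
The terms linear in $\log_{x_i}y_i$ cancel exactly, and what remains is
$\Psi''\ge-O(\eta)\sum|W_i|^2$.

Let $\eta\to0$, shrink $O$ to the original chain, and pass to limits of the
vectors $e_i,\nu_i,\omega$. An admissible field is determined by $W_0$,
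the positive multiples, and the numbers $\ip{W_i}{e_i}$. With these fixed,
it depends continuously on the $e_i$. So both conclusions pass to the limit.
\end{proof}

\section{Weighted chains}\label{sec:chains}

Fix a component $Y$ of $\bd X$ and a point $p\in Y$, and put
$u=d_\bd(p,\cdot)$. This section proves the main estimate.

\begin{proposition}\label{extension}
Let $q\in Y$ and $0<r=u(q)<1/4$. Let $1<L_0<L$ and $R>0$, and suppose that
\begin{equation}\label{noshort}
 u(y)+L_0|yq|\ge u(q)\qquad\text{for all }y\in Y\cap\overline B_R(q).
\end{equation}
For $x\in X$ define
\begin{equation}\label{U}
 U(x)=\min\{\,u(y)+L|yx| : y\in Y\cap\overline B_R(q)\,\}.
\end{equation}
Then, for every $\lambda>L^2\cs(r)$, the function $\md\circ U$ is
$\lambda$-concave in a neighborhood of $q$ in $X$.
\end{proposition}

By \eqref{noshort}, $U(q)=r$, and any minimizer $y$ in \eqref{U} satisfies
$(L-L_0)|qy|\le2L|qx|$. In particular, $y\to q$ as $x\to q$. Fix $\lambda'$
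with $L^2\cs(r)<\lambda'<\lambda$. Choose $0<\delta<1/4$ so that, for
$x\in B_\delta(q)$ and every minimizer $y$, we have $|qy|<R$,
$0<u(y)\le U(x)<1/4$, and
\begin{equation}\label{delta}
 \max\bigl\{\sn(U(x))\bigl(\ct(u(y))+L|yx|\bigr),\ L^2\cs(U(x))\bigr\}<\lambda'.
\end{equation}
Fix a compact set $\cK\subset B_\delta(q)\cap X^\circ$.

\subsection{Minimizing chains}

For $k\ge1$ put $w=\sqrt{1+k^2f^2}$; this function is $k$-Lipschitz.
Consider chains $x_0,\dots,x_{N+1}$ with $x_N\in\overline B_R(q)$ and
$x_{N+1}=x\in\cK$. Write $w_i=w(x_i)$ and set
\begin{equation}\label{E}
 E=\frac k2|px_0|^2+\sum_{i=1}^N\bigl(w_id_i+kd_i^2\bigr)+Ld_{N+1}.
\end{equation}
Let $V_{k,N}(x)$ be the minimum of $E$ over such chains. It is attained
because $X$ is proper, and it is $L$-Lipschitz in $x$. Sums without limits
run over $1\le i\le N$. The \emph{broken line} of a chain is the union of
shortest paths $[x_0x_1],\dots,[x_{N-1}x_N]$, and $\bar f$ is the maximum
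of $f$ on it.

Repeating a vertex does not change $E$. Inserting the midpoint of the
$i$th edge, $i\le N$, lowers $E$ by at least $kd_i^2/4$. Thus $V_{k,N}$
is nonincreasing in $N$, and so converges uniformly on $\cK$. For
minimizing chains it follows that
\begin{equation}\label{mesh}
 \frac k4\sum d_i^2\le V_{k,N}(x)-V_{k,2N}(x)\longrightarrow0
 \qquad(N\to\infty,\ k\text{ fixed}).
\end{equation}
Choose $N(k)\ge k^2$ so that $k\sum d_i^2\le1/k$ for all minimizing chains
with $N\ge N(k)$. Below we always assume $N\ge N(k)$.

\begin{lemma}\label{converge}
As $k\to\infty$, $V_{k,N}\to U$ uniformly on $\cK$. Every sequence of
minimizing chains with $k\to\infty$ has a subsequence along which $x$
converges, $x_N$ converges to a minimizer $y$ in \eqref{U} for the limit
of $x$, and
\[
 |px_0|\to0,\qquad \bar f\to0,\qquad \sum d_i\to u(y),\qquad
 \sum(w_i-1)d_i\to0 .
\]
\end{lemma}

\begin{proof}
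Equally spaced points on a $d_\bd$-shortest path from $p$ to a minimizer
in \eqref{U} give $V_{k,N}\le U+1/k$. Thus $E$ is bounded on minimizing
chains, and $|px_0|\to0$. The integral of $w$ over the broken line is at
most $E$. Since $w\ge kf$ and $f$ is $1$-Lipschitz, we get
$\bar f^2\le f_0^2+2E/k\to0$.

A subsequence of the broken lines therefore converges to a path in $\bd X$
from $p$ to some $y\in Y\cap\overline B_R(q)$. By lower semicontinuity of
length, $\liminf\sum d_i\ge u(y)$. Finally,
\[
 U(x)+\frac1k\ge E\ge\sum d_i+\sum(w_i-1)d_i+L|x_Nx| .
\]
In the limit the right side is at least $u(y)+L|yx|\ge U(x)$. Equality
must hold throughout, which proves all the assertions.
\end{proof}

From now on $k$ is large. Then $x_N$ lies in the open ball $B_R(q)$, and
$d_{N+1}>0$ because $f$ is bounded away from zero on $\cK$. The other edges
also have positive length. Indeed, $\sum d_i>0$, and otherwise we could
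delete a repeated vertex and bisect a nontrivial edge.

Introduce the time steps $h_i=d_i/w_i$ and the times $t_i=h_1+\dots+h_i$,
with $t_0=0$.

\begin{lemma}[Depth of the vertices]\label{depth}
For each large $k$ there is $c_k>0$ such that, for all large $N$, every
minimizing chain has $f_i\ge c_k$ for $0\le i\le N$. Moreover,
\begin{equation}\label{turn}
 \sum_{j<l\le i}h_lk^2f_l\ge a(t_i-t_j)-o(1)\qquad(k\to\infty),
\end{equation}
uniformly over minimizing chains and $0\le j<i\le N$.
\end{lemma}

\begin{proof}
Put $\tau_i=w_i+2kd_i$. On the $i$th edge let $\psi$ be $\tau_i$ times the
arclength derivative of $f$. Move $x_i$, $1\le i<N$, with velocity
$\nabla f$; this makes sense even if $x_i\in\bd X$. The first variation
inequality, (F1), and $|\nabla f|\le1$ give
\[
 \tau_i\,df(\dir{x_i}{x_{i-1}})+\tau_{i+1}\,df(\dir{x_i}{x_{i+1}})
 \le h_ik^2f_i .
\]
That is, $\psi$ jumps by at most $h_ik^2f_i$ at $x_i$.

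The same variation at $x_0$ bounds the initial value of $\psi$ by
$-k|px_0|\,df(\dir{x_0}p)$, or by zero if $x_0=p$. Since $f''\le f$,
\[
 0=f(p)\le f_0\cosh|px_0|+df(\dir{x_0}p)\sinh|px_0| .
\]
So the initial value of $\psi$ is at most $2kf_0$.

For $\eta>0$, the ratio $\psi/(f+\eta)$ thus starts at a value at most $2k$.
It grows by at most $\tau_id_i$ along the $i$th edge and by at most
$k^2d_i$ at $x_i$. Hence it is bounded above by a constant depending only
on $k$. As $\tau_i\ge1$, the same constant bounds the derivative of
$\log(f+\eta)$ along the broken line. Letting $\eta\to0$, we obtain
$f_N\le C_kf_i$ for all $i\le N$. Moving $x_N$ toward $x$ gives
$L\le w_N+3kd_N$. By \eqref{mesh}, $w_N\ge(1+L)/2$ for large $N$.
This bounds $f_N$, and hence every $f_i$, from below.

In \eqref{turn} we may assume that $a>\bar f$ and $t_i-t_j>2\sqrt{\bar f}$,
since the left side is nonnegative and $\bar f\to0$. Parametrize the
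broken line by $t$, with speed $w_l$ on the $l$th edge. On this edge,
\[
 \frac{d\psi}{dt}\le-(a-\bar f),\qquad
 \psi=\frac{\tau_l}{w_l}\,\frac{df}{dt},\qquad 1\le\frac{\tau_l}{w_l}\le3 .
\]
Since $0\le f\le\bar f$, there is a time within $\sqrt{\bar f}$ after $t_j$
where $\psi\le3\sqrt{\bar f}$. Likewise, there is a time within
$\sqrt{\bar f}$ before $t_i$ where $\psi\ge-3\sqrt{\bar f}$. Comparing these
values gives
\[
 -6\sqrt{\bar f}\le\sum_{j<l\le i}h_lk^2f_l
 -(a-\bar f)\Bigl(t_i-t_j-2\sqrt{\bar f}\Bigr).\qedhere
\]
\end{proof}

\subsection{A Riccati equation}

Write $\chi_i=k^2f_i^2=w_i^2-1$. By Lemma~\ref{converge}, as $k\to\infty$,
\begin{equation}\label{time}
 \sum h_i\chi_i\le2\sum(w_i-1)d_i\to0,\qquad
 0\le\sum d_i-t_N\le\sum(w_i-1)d_i\to0 .
\end{equation}
The numbers $\mu_i$ in the next lemma record the gain from strong
convexity. They vanish when $a=0$.

\begin{lemma}\label{riccati}
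For every minimizing chain one can choose $\mu_i\in[0,k^2f_i]$ so that the
continuous solution of
\begin{equation}\label{beta}
 \dot\beta=-\beta^2-\kappa+(1-\kappa)\chi_i-a\mu_i
 \quad\text{on }(t_{i-1},t_i),\qquad \beta(0)=2k,
\end{equation}
exists on $[0,t_N]$ and satisfies $\sqrt2<\beta\le2k+1$ for large $k$.
Also, $\beta(t_N)-\ct(t_N)\to0$ as $k\to\infty$, uniformly over
minimizing chains.
\end{lemma}

\begin{proof}
Put $S_0=0$, $S_i=\min\{S_{i-1}+h_ik^2f_i,\ at_i\}$, and
$\mu_i=(S_i-S_{i-1})/h_i$. Then $0\le\mu_i\le k^2f_i$, and
\[
 S_i=\min_{0\le j\le i}\Bigl(at_j+\sum_{j<l\le i}h_lk^2f_l\Bigr).
\]
By \eqref{turn}, $S_i-at_i\to0$ uniformly. Regard $\mu$ and $\chi$ as step
functions of $t$. By \eqref{time},
\[
 I(t)=\int_0^t\bigl(a\mu-a^2-(1-\kappa)\chi\bigr)
\]
tends to zero uniformly on $[0,t_N]$. The substitution $z=1/(\beta+I)$
turns \eqref{beta} into
\[
 \dot z=(1-Iz)^2+\bk z^2,\qquad z(0)=1/(2k).
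\]
Here $t_N<1/4$ for large $k$, and $|\bk|\le2$. By continuous dependence,
$z-1/\ct$ tends to zero uniformly. In particular, $z$ is increasing and
less than $1/2$. Since $t_N$ stays away from zero, the assertions follow.
\end{proof}

\subsection{The sliding field}

We now estimate the formal derivatives \eqref{formal} of $E$. This is a
computation in $\R^n$. It compares the second variation with the
increments of an indefinite quadratic form along the chain.

\begin{lemma}\label{slide}
Fix a large $k$. There is a sequence $\eps_N\to0$ such that the following
holds for all large $N$ and every minimizing chain. Suppose that vectors
$e_i,\nu_i,\omega$ are given for which $E'=0$ on all fields with
$W_{N+1}=0$, and $E''\ge0$ on the admissible ones among them. Then every
$W_{N+1}\in\R^n$ extends to an admissible field with
\[
 E'=L\ip{e_{N+1}}{W_{N+1}},\qquad
 E''\le\bigl(\beta(t_N)+Ld_{N+1}+\eps_N\bigr)\,|W_{N+1}^\perp|^2 ,
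\]
where $\perp$ refers to $e_{N+1}$.
\end{lemma}

\begin{proof}
Put $v_i=(w_i+2kd_i)e_i$ for $1\le i\le N$, and $v_{N+1}=Le_{N+1}$.
The vanishing of $E'$ means that
\begin{equation}\label{balance}
 v_1=k|px_0|\,\omega,\qquad v_{i+1}=v_i+h_ik^2f_i\nu_i\quad(1\le i\le N).
\end{equation}
This gives the formula for $E'$ on every field.

\smallskip\noindent\textbf{The field.}
Write $\beta_i=\beta(t_i)$. For a parameter $s\in\R$, put
$W_N=W_{N+1}^\perp+se_{N+1}$, and define the other vectors backward by
\begin{equation}\label{field}
 W_{i-1}=W_i-h_iZ_i,\qquad
 Z_i=\beta_i\bigl(W_i-\ip{W_i}{v_i}v_i\bigr)-\frac{\ip{W_i}{\nu_i}}{f_i}\,v_i .
\end{equation}
The last term is the sliding. The component orthogonal to $e_i$ is
multiplied by $1-h_i\beta_i$, so the field is admissible for large $N$.

Constants in the symbols $O(\cdot)$ below may depend on $k$, but not on $N$
or on the chain. By Lemmas~\ref{depth} and~\ref{riccati},
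$|Z_i|=O(|W_i|)$. Since $\sum h_i<1$, it follows that $|W_i|=O(|W_N|)$ for
all $i\le N$. Set
\[
 G_i=|W_i|^2-\ip{W_i}{v_{i+1}}^2\qquad(0\le i\le N).
\]

\smallskip\noindent\textbf{One edge.}
We claim that, for $1\le i\le N$,
\begin{equation}\label{cell}
 (w_id_i+kd_i^2)''\le\beta_iG_i-\beta_{i-1}G_{i-1}+O(h_i^2)|W_i|^2 .
\end{equation}
Drop the index $i$, and write $\approx$ for equality up to $O(h^2)|W|^2$.
Put
\[
 \alpha=\ip Wv,\qquad \gamma=\ip W\nu,\qquad G=|W|^2-\alpha^2,\qquad
 A=\beta kf\alpha,\qquad B=k\gamma .
\]
Note that $A^2=\beta^2\chi\alpha^2$ and $|v|^2=w^2+O(h)=1+\chi+O(h)$.
From \eqref{balance} and \eqref{field},
\begin{align*}
 G_i&\approx G-2hk^2f\alpha\gamma,\\
 G_{i-1}&\approx G-2h\ip{W-\alpha v}Z
 \approx G-2h\bigl[\beta(G+\chi\alpha^2)+k^2f\alpha\gamma\bigr].
\end{align*}
Together with \eqref{beta}, this gives
\begin{equation}\label{increment}
 \beta_iG_i-\beta_{i-1}G_{i-1}\approx
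 h\bigl[\bigl(\beta^2-\kappa+(1-\kappa)\chi-a\mu\bigr)G+2A^2\bigr].
\end{equation}

For the left side of \eqref{cell}, formulas \eqref{formal} give
\begin{align*}
 d'&=-\frac hw\Bigl(\beta\chi\alpha+\frac{w^2\gamma}f\Bigr)+O(h^2)|W|,&
 d''&\approx\Bigl(\frac{h^2\beta^2}d-\kappa d\Bigr)|W^\perp|^2,\\
 w'&=\frac{k^2f\gamma}w,&
 w''&=\frac{k^2\gamma^2}{w^3}+\frac{k^2f}w(f-a)|W|^2 .
\end{align*}
In particular, $(kd^2)''\approx0$. We have $d=hw$, $|W|^2=G+\alpha^2$, and
$|W^\perp|^2=G+\chi\alpha^2/w^2+O(h)|W|^2$. Using $\mu\le k^2f$ in the last
line, we obtain
\begin{align*}
 wd''&\approx h\bigl[(\beta^2-\kappa-\kappa\chi)G+A^2/w^2-\kappa\chi\alpha^2\bigr],\\
 2w'd'&\approx-2h\bigl[\chi AB/w^2+B^2\bigr],\\
 w''d&\le h\bigl[B^2/w^2+(\chi-a\mu)(G+\alpha^2)\bigr].
\end{align*}
Add these three lines and subtract \eqref{increment}. The terms containing
$G$ cancel. Since $1/w^2=1-\chi/w^2$, the remainder is $h$ times
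\[
 \bigl((1-\kappa)\chi-a\mu\bigr)\alpha^2-A^2-B^2-\frac\chi{w^2}(A+B)^2 .
\]
This is nonpositive, because $\beta^2>2\ge1-\kappa$. The claim is proved.

\smallskip\noindent\textbf{The two ends.}
Suppose that
\begin{equation}\label{start}
 \ip{W_0}{v_1}=0 .
\end{equation}
Then $W_0\perp\omega$, so
$(\frac k2|px_0|^2)''\le2k|W_0|^2=\beta_0G_0$. On the last edge,
\[
 d_{N+1}''\le d_{N+1}|W_{N+1}^\perp|^2,\qquad
 G_N=|W_{N+1}^\perp|^2-(L^2-1)s^2 .
\]
Sum \eqref{cell} over $i$. By \eqref{mesh}, there is a sequence
$\eps_N\to0$ such that \eqref{start} implies
\begin{equation}\label{total}
 E''\le(\beta_N+Ld_{N+1}+\eps_N)|W_{N+1}^\perp|^2
 -\bigl(\beta_N(L^2-1)-\eps_N\bigr)s^2 .
\end{equation}
For large $N$ the coefficient of $s^2$ is negative.

It remains to arrange \eqref{start}. Its left side is linear in the pair
$(W_{N+1},s)$. It cannot vanish at $(0,1)$, since then \eqref{total} would
give an admissible field with $W_{N+1}=0$ and $E''<0$. Hence, for every
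$W_{N+1}$, some value of $s$ satisfies \eqref{start}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{extension}]
By \eqref{delta}, \eqref{time}, and Lemmas~\ref{converge}
and~\ref{riccati}, for large $k$ every minimizing chain satisfies
\begin{equation}\label{final}
 \max\bigl\{\sn(E)\bigl(\beta(t_N)+Ld_{N+1}\bigr),\ L^2\cs(E)\bigr\}<\lambda'.
\end{equation}
Fix such a $k$. Take $N$ so large that Lemmas~\ref{depth} and~\ref{slide}
apply and $\lambda'+\eps_N<\lambda$. We show that $F=\md\circ V_{k,N}$ is
$\lambda$-concave in the interior of $\cK$.

Suppose not. Then there are a unit-speed shortest path $c\colon[0,\ell]\to X$
in the interior of $\cK$ and a polynomial $\phi$ with $\phi''=\lambda$ such
that $F\circ c-\phi$ vanishes at both ends and has a negative minimum.
After shortening $c$, we may assume that it is the only shortest path
between its ends $o_1=c(0)$ and $o_2=c(\ell)$. For large $M$, minimize
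\[
 \Psi=\md(E)-\phi(|o_1x|)+M\bigl(|o_1x|+|o_2x|-\ell\bigr)
\]
over $x\in\cK$ and chains that minimize $E$ for this $x$. As $M\to\infty$,
the minimizing points $x$ accumulate only at points of $c$ where
$F\circ c-\phi$ is minimal. These are interior points of $c$. Since $\md$
increases near the values $V_{k,N}(x)$, for large $M$ we have an
unconstrained local minimum of $\Psi$ among all chains. By
Lemma~\ref{depth}, Proposition~\ref{model} applies to it.

Let $\omega_1,\omega_2$ be the unit vectors assigned to $|o_1x|$ and
$|o_2x|$. The equation $\Psi'=0$ at the vertex $x$ reads
\[
 L\sn(E)\,e_{N+1}-\phi'(|o_1x|)\,\omega_1+M(\omega_1+\omega_2)=0 .
\]
Thus $|\omega_1+\omega_2|=O(1/M)$. On fields with $W_{N+1}=0$, the
conclusions for $\Psi$ are exactly the hypotheses of Lemma~\ref{slide}.
Apply that lemma to $W_{N+1}=\omega_1$. For the resulting field,
$|o_1x|'=1$, $|o_1x|''=0$, and $|o_2x|''=O(1/M^2)$. By \eqref{final} and
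$\sn(E)\le1$,
\[
 0\le\Psi''=\sn(E)E''+\cs(E)(E')^2-\lambda+O(1/M)
 \le\lambda'+\eps_N-\lambda+O(1/M).
\]
This is impossible for large $M$.

Now let $k\to\infty$. Since $\cK$ was arbitrary, $\md\circ U$ is
$\lambda$-concave in $B_\delta(q)\cap X^\circ$. By continuity it is
$\lambda$-concave in $B_\delta(q)$.
\end{proof}

\section{Concavity along the boundary}\label{sec:boundary}

A function that is concave in $X$ need not be concave along shortest paths
of the boundary. It is enough, however, that it does not increase in the
inward direction. Call $z\in\bd X$ a \emph{half-space point} if
$T_zX=[0,\infty)\times\bd T_zX$, and let $\mathbf n$ denote the unit vector
along the first factor.

\begin{lemma}\label{double}
Let $H$ be $\lambda$-concave in an open set $O\subset X$. Suppose that
$d_zH(\mathbf n)\le0$ at every half-space point $z\in O$. Then $H$ is
$\lambda$-concave along unit-speed $d_\bd$-shortest paths in $O$.
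\end{lemma}

\begin{proof}
By (F4), it suffices to show that the lift of $H$ to the double is
$\lambda$-concave. By approximation and (F3), we need only consider a
shortest path with ends off $\bd X$ that crosses $\bd X$ at one point $z$.
Its two halves project to shortest paths in $X$, with initial directions
$\xi_1,\xi_2\in T_zX$. We must show that $dH(\xi_1)+dH(\xi_2)\le0$.

Since $\rho''\le\rho$ and the ends are interior, $d\rho(\xi_1)>0$.
Thus $\xi_1$ differs from its mirror image in the tangent cone of the
double. Both lie in the Euclidean factor of that cone, and the reflection
reverses their difference. Split off the line spanned by this difference.
The fixed set of the reflection lies in the orthogonal factor and
separates the cone, so it is that whole factor. Hence $z$ is a half-space
point, and $\xi_{1,2}=(b,\pm\zeta)$ with $b>0$ and $\zeta$ in the Euclidean
factor. The midpoint of $\xi_1$ and $\xi_2$ is $b\mathbf n$. By concavity of
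the differential, $dH(\xi_1)+dH(\xi_2)\le2b\,dH(\mathbf n)\le0$.
\end{proof}

\begin{lemma}\label{inward}
In Proposition~\ref{extension}, put $\theta=\sqrt{L^2-1}$. Then
$d_zU(\mathbf n)\le\theta$ at all half-space points $z$ close to $q$.
\end{lemma}

\begin{proof}
Every vector $\xi\in T_zX$ satisfies $\ip\xi{\mathbf n}\ge0$. If $U(z)$ has
a minimizer $y\ne z$, then $dU(\mathbf n)\le-L\ip{\dir zy}{\mathbf n}\le0$.

Otherwise $U(z)=u(z)$. Let $y_t$ be the point at parameter $t$ on a
unit-speed $d_\bd$-shortest path from $z$ to $p$. Take $x_s$ with
$\log_zx_s=s\mathbf n+o(s)$, and put $t=s/\theta$. Hinge comparison gives
$|x_sy_t|\le\sqrt{s^2+t^2}+o(s)$. Hence
\[
 U(x_s)\le u(z)-t+L\sqrt{s^2+t^2}+o(s)=U(z)+\theta s+o(s).\qedhere
\]
\end{proof}

The function $U$ may be smaller than $u$ at boundary points arbitrarily
close to $q$. The following lemma on functions of one variable deals with
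this. We say that $g$ has \emph{no convex corners} if, at every $s$,
\[
 \limsup_{t\to0+}\frac{g(s+t)+g(s-t)-2g(s)}t\le0 .
\]

\begin{lemma}\label{baire}
Let $g$ be a continuous function on an open interval $I$, with no convex
corners. Suppose that $I$ is covered by relatively closed sets
$I_1,I_2,\dots$, and that near each point of $I_j$ the function $g$ agrees
on $I_j$ with a concave function. Then $g$ is concave.
\end{lemma}

\begin{proof}
Let $S$ be the relatively closed set of points near which $g$ is not
concave, and suppose that $S\ne\varnothing$. By Baire's theorem, there are
an open interval $J$ meeting $S$ and a concave function $\phi$ on $J$ with
$g=\phi$ on $S\cap J$. Since $g$ is not concave on $J$, a strictly convex
quadratic polynomial touches it from below at some point of $J$. Translate
this point to $0$ and subtract an affine function from $g$ and $\phi$.
Then $g(0)=0$ and $g(s)\ge\eps s^2$ near $0$, for some $\eps>0$. In
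particular, $0\in S$.

Either $S$ accumulates at $0$ from the right, or $g$ is concave on an
interval with left end $0$. In both cases $g$ agrees with a concave
function at $0$ and along a sequence $t_i\downarrow0$. As $g(t_i)>0$,
concavity gives $g(t_i)\ge bt_i$ for some $b>0$. Since $g(-t_i)\ge0$, there
is a convex corner at $0$, a contradiction.
\end{proof}

\section{Proof of Theorems~\ref{main} and~\ref{gauss}}\label{sec:proof}

We use induction on $n$ through the spaces of directions, as Lebedeva and
Vorobyeva \cite{LV} do in the polyhedral case. For $n=2$, each component
of the boundary is a line or a circle. If $\kappa>0$, its length is at most
$2\pi/\sqrt\kappa$ \cite[3.3.5]{Pet07}. So Theorem~\ref{main} holds for
$n=2$, even if a diameter bound is included in the definition of
$\CBB(\kappa)$ in dimension one.

Let $n\ge3$, and assume Theorem~\ref{main} in dimension $n-1$. We prove
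Theorem~\ref{gauss} in dimension $n$. Taking $f=\rho$ and $a=0$ then
completes the induction, by (F3).

Keep the notation $Y,p,u$. Let $\sigma$ be a unit-speed $d_\bd$-shortest
path in $Y$, defined on an open interval, with $0<u\circ\sigma<1/4$.
Put $g=\md\circ u\circ\sigma$.

\smallskip\noindent\textbf{Corners.}
Let $q=\sigma(s)$. The boundary of $\Sigma_qX$ is connected. Otherwise, as in
\cite[\S2]{LV}, glue infinitely many copies of $\Sigma_qX$ in a row,
alternately along one boundary component and along the rest of the
boundary. By doubling and globalization, the result is an unbounded
$\CBB(1)$ space of dimension $n-1\ge2$, which is impossible. By induction,
$\bd\Sigma_qX$ is $\CBB(1)$ with diameter at most $\pi$. Hence the cone
$\bd T_qX$ over it is $\CBB(0)$ in its intrinsic metric.

Let $\gamma$ be a unit-speed $d_\bd$-shortest path from $q$ to $p$. For
fixed $b>0$ and small $t$,
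\[
 u(\sigma(s\pm t))-u(q)\le d_\bd\bigl(\sigma(s\pm t),\gamma(bt)\bigr)-bt .
\]
Rescale by $1/t$. By (F4), along subsequences $\sigma$ and $\gamma$ converge
to a line and a ray through the vertex of $\bd T_qX$. Comparison in this
cone gives
\[
 \limsup_{t\to0+}\frac{u(\sigma(s+t))+u(\sigma(s-t))-2u(q)}t
 \le2\sqrt{b^2+1}-2b .
\]
Letting $b\to\infty$, we see that $u\circ\sigma$ has no convex corners.
As $u\circ\sigma$ is Lipschitz and $\md$ is smooth and increasing, neither
has $g$.

\smallskip\noindent\textbf{The comparison inequality.}
Fix $s_0$ and $\lambda>\cs(u(\sigma(s_0)))$. We show that $g$ is
$\lambda$-concave near $s_0$.

Choose $o\in X^\circ$ with $|o\,\sigma(s_0)|<1/2$. For some constant $C$, the
function $d_o=|o\cdot|$ is $C$-concave and less than $1$ on a neighborhood
$O$ of $\sigma(s_0)$. At a half-space point $z\in O$, the inequality
$\rho''\le\rho$ along $[zo]$ gives
\[
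 \ip{\dir zo}{\mathbf n}=d\rho(\dir zo)\ge c:=\rho(o)/\sinh1 .
\]
Thus the derivative of $d_o$ in the direction $\mathbf n$ is at most $-c$.
By Lemma~\ref{double}, $d_o\circ\sigma$ is $C$-concave near $s_0$. Choose an
open interval $I\ni s_0$ with $\sigma(I)\subset O$ and
$\sup_I\cs(u\circ\sigma)<\lambda$.

Take any $L>1$ with $L^2\sup_I\cs(u\circ\sigma)<\lambda$. Put $L_0=(1+L)/2$
and $\theta=\sqrt{L^2-1}$. Let $I_j$ be the set of $s\in I$ such that
\[
 u(y)+L_0|y\,\sigma(s)|\ge u(\sigma(s))\qquad
 \text{for all }y\in Y\text{ with }|y\,\sigma(s)|<2/j .
\]
These sets are closed in $I$. They cover $I$, by the last assertion of (F4).

Let $s_1\in I_j$. Apply Proposition~\ref{extension} with $q=\sigma(s_1)$ and
$R=1/j$. Near $q$, the function
\[
 H=\md\circ U+\frac\theta c\,d_o
\]
is $(\lambda+C\theta/c)$-concave. Since $\sn(U)\le1$, Lemma~\ref{inward}
gives $dH(\mathbf n)\le0$ at half-space points near $q$. By
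Lemma~\ref{double}, $H\circ\sigma$ is $(\lambda+C\theta/c)$-concave near
$s_1$. Moreover, the definition of $I_j$ shows that
$U(\sigma(s))=u(\sigma(s))$ for $s\in I_j$ with $|s-s_1|<1/j$.

Lemma~\ref{baire} therefore applies to
\[
 g(s)+\frac\theta c\,d_o(\sigma(s))
 -\Bigl(\lambda+\frac{C\theta}c\Bigr)\frac{s^2}2 ,
\]
and this function is concave on $I$. The interval $I$ and the constants
$c,C$ do not depend on $L$. Letting $L\to1$, we conclude that $g$ is
$\lambda$-concave on $I$.

\smallskip\noindent\textbf{Globalization.}
Since $\cs=1-\bk\md$, we have proved that
\[
 g''+\bk g\le1 .
\]
For a shortest path through $p$, this holds with equality. Thus the
inequality holds for every $p\in Y$ and every shortest path of $Y$ within
intrinsic distance less than $1/4$ of $p$. This is the triangle comparison
for curvature at least $\bk$ at small scales. By (F4), $(Y,d_\bd)$ is a
complete, locally compact length space. The globalization theorem
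\cite[Thm.~8.31]{Found} shows that it is $\CBB(\kappa+a^2)$.
\hfill$\square$

\section{Further remarks}\label{sec:further}

\noindent\textbf{Convex hypersurfaces.}
Let $A$ be an Alexandrov space without boundary, with curvature at least
$\kappa$, and let $D\subset A$ be a closed convex set with nonempty
interior. Then $D$ is an Alexandrov space whose boundary is its
topological boundary in $A$ \cite[Thm.~1.1]{KZ}. By Theorem~\ref{main},
every component of this convex hypersurface is $\CBB(\kappa)$.
This removes the smoothability and compactness assumptions from
\cite[Thm.~1]{Leb}.

\smallskip\noindent\textbf{Graphs.}
If $\phi$ is a concave Lipschitz function on such a space $A$, the region
below its graph is convex in $A\times\R$. So the graph is
$\CBB(\min\{\kappa,0\})$ in its intrinsic metric. The deformation by graphs
proposed in \cite[\S9]{Pet07} thus applies without a smoothability or
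polyhedral hypothesis.

\smallskip\noindent\textbf{Sharpness and size of the boundary.}
Let $X=\overline B_R(o)$ be a ball in the model space of curvature $\kappa$,
with $R\le\pi/(2\sqrt\kappa)$ if $\kappa>0$. The function
\[
 f=\frac{\md_\kappa(R)-\md_\kappa(|o\cdot|)}{\sn_\kappa(R)}
\]
is $1$-Lipschitz and satisfies $f''=-\kappa f-a$ with $a=\ct_\kappa(R)$.
The boundary sphere has curvature exactly $\kappa+a^2$. For any $X$ as in
Theorem~\ref{gauss} with $\kappa+a^2>0$, the usual comparison theorems now
bound the intrinsic diameter and the volume of each boundary component by
those of the $(n-1)$-sphere of curvature $\kappa+a^2$. For $a=0$, the volume
bound is due to Petrunin \cite[3.3.5]{Pet07}.

\smallskip\noindent\textbf{Related questions.}
The proof uses that the boundary is the zero set of a semiconcave function
defined on one side of it. It does not address extremal subsets of higher
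codimension. Nor does it address the lifting of convex hypersurfaces to
approximating spaces, for which we refer to \cite{Leb}.

\section*{Disclosure}

This paper was written by Claude, an AI system developed by Anthropic.
It has not been refereed.

\end{document}
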